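\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Inf}{\mathbf{Inf}}
\newcommand{\NS}{\mathbf{NS}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dv}{div}

\title{A Sharp Dimension-Free Directed Poincar\'e Inequality for Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
De, Nadimpalli and Servedio proved quantitative correlation inequalities for convex sets and functions in Gaussian space, guided by an analogy with monotone Boolean functions. On the monotone side there is also a converse theory: directed isoperimetric inequalities say that a function whose derivatives are seldom negative is close to monotone, with no loss in the dimension. We establish such a theory for convexity, using optimal transport from a specially chosen base measure.
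\begin{itemize}
\item Under the Gaussian measure, and under every strongly log-concave measure,
\[
\inf_{g\text{ convex}}\E\big[(f-g)^2\big]\le \tfrac12\,\E\big[\|(\nabla^2f)_-\|_F^2\big].
\]
The constant $1/2$ is optimal in every dimension.
\item A noise-stable set whose random restrictions have almost non-negative influences is close to a convex set. The bounds are polynomial and do not involve the dimension.
\item Convex sets of Gaussian surface area at most $\Gamma$ can be distinguished from sets $\eps$-far from convex with $n^2\cdot\poly(\Gamma/\eps)$ non-adaptive queries, and the exponent $2$ is optimal. For every $c>0$ and a suitable constant $\eps$, testing convexity takes $n^{2-c}$ non-adaptive queries and $n^{1-c}$ adaptive queries. The previous two-sided lower bounds were $n^{1/4-c}$ and $\Omega(\log n)$.
\end{itemize}
\end{abstract}

\section{Introduction}

Many correlation inequalities come from a sign condition on derivatives. Monotone functions have non-negative first derivatives, which leads to the Harris--Kleitman inequality and to Talagrand's quantitative form of it \cite{Tal96}. Convex functions have positive semidefinite Hessians, which leads to the Gaussian inequalities of Hu \cite{Hu97} and Harg\'e \cite{Har04}. Royen's theorem \cite{Roy14} is the counterpart for symmetric convex sets.

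De, Nadimpalli and Servedio \cite{DNS20} made the inequalities of Royen and Hu quantitative. In doing so they found that the degree-$2$ Hermite coefficients of a symmetric convex set behave like the influences of a monotone function. In particular, once negated they are non-negative. This suggested that the theory of monotone functions should have a parallel for convexity \cite{DNS22,CDNSW24}.

\subsection{Directed Inequalities}

A central part of the monotone theory concerns the converse direction. If the sign condition fails only a little, must the function be nearly monotone? The directed Poincar\'e inequality of Goldreich et al.\ \cite{GGLRS00} and the directed isoperimetric inequality of Khot, Minzer and Safra \cite{KMS18} say that it must. The latter gives an $\widetilde O(\sqrt n)$-query monotonicity tester, whose exponent is optimal for non-adaptive algorithms \cite{CDST15}. Ferreira Pinto \cite{FP24} proved a dimension-free $L^2$ version on $[0,1]^n$.

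These proofs repair a function one coordinate at a time, by sorting or by a one-dimensional flow. Convexity cannot be repaired in this way, since it constrains all directions at once. Passing to the convex envelope does not help either, because the envelope is sensitive to sets of negligible measure. We know of no earlier dimension-free inequality of this type for convexity.

The corresponding testing problem was raised by Rademacher and Vempala \cite{RV04} for Lebesgue measure. In Gaussian space, the tester of \cite{CFSS17} uses $2^{\widetilde O(\sqrt n)/\eps^2}$ samples. It rests on the learning algorithm of \cite{KOS08}, whose cost is $n^{\poly(\Gamma/\eps)}$ for sets of surface area $\Gamma$. The best two-sided lower bounds \cite{CDNSW24} are $n^{1/4-c}$ non-adaptive queries and $\Omega(\log n)$ adaptive queries.

\subsection{Our Contributions}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
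\begin{tabular}{@{}lcc@{}}
\toprule
 & Monotonicity & Convexity\\
\midrule
Quantitative correlation & \cite{Tal96} & \cite{DNS20}\\
Directed inequality, real-valued functions & \cite{FP24} & Theorem~\ref{thm:main}\\
Directed inequality, sets & \cite{GGLRS00,KMS18} & Theorem~\ref{thm:sets}\\
Non-adaptive testing exponent & $1/2$ \cite{KMS18,CDST15} & $2$ (Theorems~\ref{thm:test}, \ref{thm:lower})\\
\bottomrule
\end{tabular}
\caption{The two theories. The last entry refers to convex sets of bounded Gaussian surface area.}
\end{table}

Write a symmetric matrix as $A=A_+-A_-$, with $A_\pm\succeq0$ and $A_+A_-=0$, and let $\|\cdot\|_F$ be the Frobenius norm. A probability measure $\mu=e^{-V}dx$ on an open convex set $\Omega\subseteq\R^n$ is \emph{strongly log-concave} if $V-|x|^2/2$ is a finite convex function on $\Omega$. The main example is the standard Gaussian measure $\gamma$.

\begin{theorem}[Main Theorem]\label{thm:main}
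Let $\mu$ be strongly log-concave and let $\mathcal C$ be the cone of convex functions in $L^2(\mu)$. Let $f\in C^2(\Omega)\cap L^2(\mu)$.
\begin{enumerate}
\item[(i)] If $h\in L^2(\mu)$ satisfies $\E_\mu[hg]\ge0$ for all $g\in\mathcal C$, then
\[
\E_\mu[hf]\ \ge\ -\Big(\tfrac12\,\E_\mu[h^2]\cdot\E_\mu\|(\nabla^2f)_-\|_F^2\Big)^{1/2}.
\]
\item[(ii)] $\displaystyle \min_{g\in\mathcal C}\E_\mu\big[(f-g)^2\big]\le\tfrac12\,\E_\mu\|(\nabla^2f)_-\|_F^2$.
\end{enumerate}
For $\mu=\gamma$, every quadratic polynomial gives equality in (ii).
\end{theorem}

Part (i) takes any qualitative correlation inequality for convex functions as a black box and returns a quantitative inequality for arbitrary smooth functions. The inequalities of Hu and Harg\'e supply examples of such $h$.

To state the version for sets we need a matrix of influences. Throughout, $G$ and $G'$ are independent standard Gaussian vectors.

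\begin{definition}
The \emph{influence matrix} of a measurable set $T\subseteq\R^n$ is
\begin{equation}\label{eq:inf}
\Inf[T]:=\gamma(T)^2\big(I-\Cov(G\mid G\in T)\big)
=\E\Big[\one_T(G)\one_T(G')\Big(I-\tfrac12(G-G')(G-G')^{\top}\Big)\Big].
\end{equation}
For $t>0$ and $x\in\R^n$, the \emph{restriction} of a set $S$ is $S_{t,x}:=\{z: e^{-t}x+\sqrt{1-e^{-2t}}\,z\in S\}$. The \emph{negative influence} and the \emph{noise sensitivity} of $S$ at scale $t$ are
\[
N_t(S):=\E_{x\sim\gamma}\big\|\Inf[S_{t,x}]_-\big\|_F,\qquad
\NS_t(S):=\E_{x\sim\gamma}\big|\one_S(x)-\gamma(S_{t,x})\big|.
\]
\end{definition}

If $T$ is symmetric and $|v|=1$, then $v^\top\Inf[T]v$ is $\sqrt2\,\gamma(T)$ times the influence of $T$ along $v$ in the sense of \cite{DNS20}. If $T$ is convex, then $\Inf[T]\succeq0$ by the Brascamp--Lieb inequality \cite{BL76}. Hence $N_t(S)=0$ for convex $S$. The next theorem is a quantitative converse. We write $\dist(S):=\inf\{\gamma(S\triangle K):K\text{ convex}\}$.

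\begin{theorem}\label{thm:sets}
There is an absolute constant $C$ such that for every $n$, every measurable $S\subseteq\R^n$ and every $0<\tau\le1/2$,
\[
\dist(S)\le C\Big(\NS_\tau(S)+\tau+\tau^{-C}\max_{t\in\mathcal T}N_t(S)\Big),
\qquad \mathcal T:=\{\tau,2\tau,4\tau,\dots\}\cap(0,2).
\]
\end{theorem}

Because this bound is dimension-free, the only dependence on $n$ in the resulting tester comes from estimating an $n\times n$ matrix.

\begin{theorem}\label{thm:test}
Given $\Gamma\ge1$ and $0<\eps<1$, there is a non-adaptive algorithm that makes $n^2\cdot\poly(\Gamma/\eps)$ membership queries to a measurable set $S\subseteq\R^n$ and has the following guarantee. With probability at least $2/3$, it accepts if $S$ is convex with Gaussian surface area at most $\Gamma$, and it rejects if $\dist(S)\ge\eps$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every $c\in(0,1)$ there is $\eps>0$ such that the following holds for all large $n$. Suppose an algorithm accepts every ellipsoid and rejects every $S$ with $\dist(S)\ge\eps$, each with probability at least $2/3$. Then it makes at least $n^{1-c}$ queries. If it is non-adaptive, it makes at least $n^{2-c}$ queries.
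\end{theorem}

Ellipsoids have Gaussian surface area at most $1$ \cite{Kan11}, so the exponent $2$ in Theorem~\ref{thm:test} is optimal. Every convex set has surface area $O(n^{1/4})$ \cite{Bal93}, so Theorem~\ref{thm:test} remains polynomial when no bound on $\Gamma$ is assumed. We do not determine the optimal exponent in that regime, or for adaptive testers. The constant $C$ in Theorem~\ref{thm:sets} is large, and we have not optimized it.

\subsection{The Approach}

By duality, Theorem~\ref{thm:main} reduces to bounding $\E_\nu f-\E_\mu f$, where $\nu$ is a small perturbation of $\mu$ that gives every convex function a smaller mean. We do this in two steps.

\medskip\noindent\textbf{Step 1.} We transport a third measure $\rho=e^{-W}$ to both $\mu$ and $\nu$, by gradients of convex functions $\psi$ and $\psi'$. We choose $\rho$ so that $\psi-\psi'$ is almost $\theta W$, for a small $\theta>0$. The displacement between the two maps is then almost $\theta\nabla W$. Integrating by parts, the first-order change in $f$ becomes a pairing of $\nabla^2f$ with the positive semidefinite matrix $\theta\nabla^2\psi$.

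\medskip\noindent\textbf{Step 2.} We bound $\theta\nabla^2\psi$ in $L^2$ by the relative entropy of $\nu$. This uses one transport inequality twice: first for a translate of $\psi$, and then for $\psi'$.

\medskip
Step~1 is a relative version of the moment measures of Cordero-Erausquin and Klartag \cite{CK15}, from which Fathi \cite{Fat19} built positive semidefinite Stein kernels. Bass martingales \cite{BBST23} also use a common base measure for two measures in convex order, and \cite{BB24} represents the difference of such measures by a positive semidefinite matrix field. Step~2 uses convexity of entropy along generalized geodesics \cite{CE02,AGS08} and Kolesnikov's Sobolev estimate \cite{Kol13}; we prove the versions we need. A formal version of our argument resembles the curvature identities for Abreu's equation \cite{Don05}, which suggested the constant $1/2$.

For sets, the natural convex function is $x\mapsto-\log\gamma(S_{t,x})$. Where $\gamma(S_{t,x})$ is tiny, $N_t(S)$ says nothing about its Hessian, and truncating the function creates concavity. We therefore take a soft maximum over dyadic values of $t$, arranged so that a coarser scale takes over before a finer one is truncated.

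\subsection{Organization}

Section~\ref{sec:prelim} collects background. Section~\ref{sec:lemma} proves the main technical lemma, and Section~\ref{sec:main} deduces Theorem~\ref{thm:main}. Section~\ref{sec:sets} proves Theorem~\ref{thm:sets}. Section~\ref{sec:test} gives the tester and the lower bounds.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural, and $D(\nu\|\mu)$ is relative entropy. The quantity $\|A_-\|_F$ is the Frobenius distance from $A$ to the positive semidefinite cone. So it is $1$-Lipschitz in $A$, and $A\succeq-B$ implies $\|A_-\|_F\le\|B\|_F$. We write $\nu\preceq_{\rm cx}\mu$ if $\int g\,d\nu\le\int g\,d\mu$ for all convex $g:\R^n\to\R$. By monotone approximation, this extends to non-negative lower semicontinuous convex $g$ that may take the value $+\infty$.

\subsection{Gaussian Space}

The Ornstein--Uhlenbeck semigroup is $P_tf(x)=\E f(e^{-t}x+\sqrt{1-e^{-2t}}\,G)$. Thus $\gamma(S_{t,x})=P_t\one_S(x)$, and $\NS_t(S)$ is the probability that $S$ separates two $e^{-t}$-correlated Gaussian points. A convex set of Gaussian surface area $\Gamma$ has $\NS_t\le2\Gamma\sqrt t$ \cite{Led94,KOS08}.

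\begin{fact}[\cite{Mau91,Dav92}]\label{fact:sep}
If $B,B'\subseteq\R^n$ are measurable and at Euclidean distance at least $d$, then $\gamma(B)\gamma(B')\le e^{-d^2/4}$ and $\ip{\one_B}{P_t\one_{B'}}\le e^{-d^2/(4t)}$.
\end{fact}

For symmetric $A$, the variable $\ip{A}{GG^\top-I}$ has mean $0$ and variance $2\|A\|_F^2$. By hypercontractivity, its $L^\ell$ norm is at most $\sqrt2\,\ell\|A\|_F$ for $\ell\ge2$.

\begin{fact}\label{fact:levels}
Let $\gamma(T)=u>0$ and $m=\E[G\mid G\in T]$. Then
\[
|m|^2\le2\log(1/u)\qquad\text{and}\qquad u\,\|I-\Cov(G\mid G\in T)\|_F\le3\sqrt u .
\]
\end{fact}
\begin{proof}
Jensen's inequality gives $e^{|m|^2}\le\E[e^{\ip mG}\mid G\in T]\le e^{|m|^2/2}/u$. Next,
\[
u\big(I-\Cov(G\mid G\in T)\big)=\E[(I-GG^\top)\one_T(G)]+u\,mm^\top .
\]
The first term has norm at most $\sqrt{2u}$ by Cauchy--Schwarz. The second has norm at most $2u\log(1/u)\le(4/e)\sqrt u$.
\end{proof}

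\subsection{Optimal Transport}

For a convex function $\psi$, we write $\nabla^2\psi$ for its Alexandrov Hessian. It exists almost everywhere and is the absolutely continuous part of the distributional Hessian, which is a positive semidefinite matrix measure. We use the following results of Brenier and McCann; see \cite{McC97} and \cite[Chapters 2 and 4]{Vil03}.

\begin{fact}\label{fact:ot}
Let $\rho$ be a positive probability density on $\R^n$, and let $\nu$ be a probability measure on the ball of radius $R$ about the origin.
\begin{enumerate}
\item[(a)] There is a unique convex $\psi$ with $\psi(0)=0$ whose gradient pushes $\rho$ to $\nu$. This \emph{potential} is $R$-Lipschitz.
\item[(b)] If $\nu$ has density $q$, then $\rho=q(\nabla\psi)\det\nabla^2\psi$ almost everywhere.
\item[(c)] For every convex $\phi:\R^n\to\R$ and Borel $q\ge0$, we have $\int q(\nabla\phi)\det\nabla^2\phi\le\int q$.
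\end{enumerate}
\end{fact}

\section{A New Transport Bound for Measures in Convex Order}\label{sec:lemma}

In this section $K$ is a convex body in the ball of radius $R$ about the origin. We fix a probability measure $\mu=e^{-V}\one_K\,dx$, where $V$ is continuous on $K$ and $V-|x|^2/2$ is convex.

\begin{lemma}[Main Technical Lemma]\label{lem:main}
Let $\nu\preceq_{\rm cx}\mu$ be a probability measure with $D:=D(\nu\|\mu)<\infty$. Let $f$ be $C^2$ near $K$, and let $b=\max_K\|\nabla^2f\|_{\rm op}$. Then
\[
\E_\nu f-\E_\mu f\le\Big(D\cdot\E_\mu\|(\nabla^2f)_-\|_F^2\Big)^{1/2}+\frac b2\,D .
\]
\end{lemma}

Call a probability density $\rho=e^{-W}$ on $\R^n$ \emph{admissible} if $W-|y|^2/2$ is Lipschitz. Such a density has Gaussian tails, and $|\nabla W|$ grows at most linearly. Let $Y\sim\rho$. Testing against $\rho$ times a cutoff function gives
\begin{equation}\label{eq:ibp}
\E\,\dv\xi(Y)=\E\ip{\xi(Y)}{\nabla W(Y)}
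\end{equation}
for every $W^{1,1}_{\rm loc}$ vector field $\xi$ of at most linear growth with $\dv\xi\in L^1(\rho)$. For a Lipschitz convex $\phi$, the singular part of $\Delta\phi$ is non-negative, so the same argument gives
\begin{equation}\label{eq:ibp2}
\E\tr\nabla^2\phi(Y)\le\E\ip{\nabla\phi(Y)}{\nabla W(Y)}.
\end{equation}

Given an admissible $\rho$, let $\psi$ and $\psi'$ be the potentials from $\rho$ to $\mu$ and to $\nu$. Put
\[
X=\nabla\psi(Y),\quad X'=\nabla\psi'(Y),\quad H=\nabla^2\psi(Y),\quad H'=\nabla^2\psi'(Y),\quad M=H^{-1/2}H'H^{-1/2}.
\]
The matrices $H$ and $H'$ are almost surely positive definite by Fact~\ref{fact:ot}(b).

\begin{claim}\label{cl:two}
For every admissible $\rho$ and every probability measure $\nu$ with $D(\nu\|\mu)<\infty$,
\[
D(\nu\|\mu)\ge\tfrac12\E|X-X'|^2+\E\big[\tr M-n-\log\det M\big],
\]
and the expression in square brackets is non-negative.
\end{claim}
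\begin{proof}
Non-negativity follows from $s-1-\log s\ge0$. By Fact~\ref{fact:ot}(b),
\[
\log\det M=V(X')-V(X)-\log\tfrac{d\nu}{d\mu}(X').
\]
Hence $\log\det M$ is integrable, and
\begin{equation}\label{eq:ent}
D(\nu\|\mu)=\E[V(X')-V(X)]-\E\log\det M .
\end{equation}

For $0<t<1$, let $X_t=(1-t)X+tX'$, which lies in $K$, and let
\[
F_t=\frac{e^{-V(X_t)}\det\big((1-t)H+tH'\big)}{\rho(Y)}=e^{V(X)-V(X_t)}\det\big(I+t(M-I)\big).
\]
Fact~\ref{fact:ot}(c), applied to $(1-t)\psi+t\psi'$, gives $\E F_t\le1$. So $\E\log F_t\le0$. Strong convexity gives
\[
V(X_t)-V(X)\le t\big(V(X')-V(X)\big)-\tfrac{t(1-t)}2|X-X'|^2 .
\]
Combining the two and dividing by $t$,
\[
\E[V(X')-V(X)]\ge\tfrac{1-t}2\E|X-X'|^2+\E\Big[\tfrac1t\log\det\big(I+t(M-I)\big)\Big].
\]
As $t\downarrow0$, the last integrand increases to $\tr M-n$, and it is bounded below by $\log\det M$. Monotone convergence and \eqref{eq:ent} finish the proof.
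\end{proof}

\begin{claim}\label{cl:sob}
For every admissible $\rho$, we have $\nabla\psi\in W^{1,2}_{\rm loc}$ and $\E\|H\|_F^2\le\E|\nabla W(Y)|^2$.
\end{claim}
\begin{proof}
Fix a unit vector $e$, and let $\nu_t$ be the law of $\nabla\psi(Y+te)$. Up to a constant, the potential from $\rho$ to $\nu_t$ is $\psi(\cdot+te)$. Put $\Delta_t=W(Y+te)-W(Y)$. By Claim~\ref{cl:two} and the data processing inequality,
\[
\tfrac12\E|\nabla\psi(Y+te)-\nabla\psi(Y)|^2\le D(\nu_t\|\mu)\le D\big(\mathrm{law}(Y+te)\,\|\,\rho\big)=\E\Delta_t .
\]
Since $\E e^{-\Delta_t}=1$, we have $\E\Delta_t=\E[e^{-\Delta_t}-1+\Delta_t]$. Also $|\Delta_t|\le|t|(O(1)+|Y|)$ for $|t|\le1$. Dominated convergence then gives
\[
\E\Delta_t=\tfrac{t^2}2\,\E(\partial_eW(Y))^2+o(t^2).
\]
So the difference quotients of $\nabla\psi$ are bounded in $L^2(\rho)$. As $\rho$ is locally bounded below, $\nabla\psi\in W^{1,2}_{\rm loc}$ and $\E|He|^2\le\E(\partial_eW(Y))^2$. Sum over an orthonormal basis.
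\end{proof}

We now choose the base measure.

\begin{claim}\label{cl:fix}
For every $\theta>0$ there is an admissible $\rho=e^{-W}$ whose potentials to $\mu$ and $\nu$ satisfy
\[
W(y)=\frac{\psi(y)-\psi'(y)}\theta+\frac{|y|^2}2+\text{\rm const}.
\]
If $\nu\preceq_{\rm cx}\mu$, then $\E|Y|^2\le n$.
\end{claim}
\begin{proof}
Let $\mathcal X$ be the set of $2R$-Lipschitz functions on $\R^n$ that vanish at $0$. It is convex, and it is compact under locally uniform convergence. For $u\in\mathcal X$, let $\rho_u\propto\exp(-u/\theta-|y|^2/2)$, and let $\psi_u,\psi_u'$ be the potentials from $\rho_u$ to $\mu,\nu$. The map $u\mapsto\psi_u-\psi'_u$ sends $\mathcal X$ to itself.

This map is continuous. If $u_k\to u$, then $\rho_{u_k}\to\rho_u$ in $L^1$. Along any subsequence on which $\psi_{u_k}$ converges locally uniformly, the gradients converge almost everywhere. The limit is therefore a potential from $\rho_u$ to $\mu$, and by uniqueness it equals $\psi_u$. The same holds for $\psi'_u$. The Schauder--Tychonoff theorem now gives a fixed point, which proves the first assertion.

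The Legendre transform $\psi^*$ is non-negative, convex and lower semicontinuous. So convex order and Young's inequality give
\[
\E\ip{X'}Y\le\E\psi(Y)+\E\psi^*(X')\le\E\psi(Y)+\E\psi^*(X)=\E\ip XY .
\]
By \eqref{eq:ibp} with $\xi(y)=y$, we conclude that $n=\theta^{-1}\E\ip{X-X'}Y+\E|Y|^2\ge\E|Y|^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Take $\rho$ from Claim~\ref{cl:fix}, and put
\[
Z:=\theta\nabla W(Y)=X-X'+\theta Y,\qquad d^2:=\E|X-X'|^2 .
\]
We first show that
\begin{equation}\label{eq:d}
d^2\le D+\theta^2n/2 .
\end{equation}
Apply $\tr Q-n-\log\det Q\ge0$ to $Q=(I+\theta H)^{1/2}M(I+\theta H)^{1/2}$. Using $\tr(HM)=\tr H'$ and $\log(1+s)\ge s-s^2/2$ for $s\ge0$, we get
\[
\tr M-n-\log\det M\ \ge\ \log\det(I+\theta H)-\theta\tr H'\ \ge\ \theta\tr H-\theta\tr H'-\tfrac{\theta^2}2\|H\|_F^2 .
\]
Claim~\ref{cl:sob}, \eqref{eq:ibp} and \eqref{eq:ibp2} give
\[
\theta\,\E\tr H=\E\ip XZ,\qquad \theta\,\E\tr H'\le\E\ip{X'}Z,\qquad\theta^2\E\|H\|_F^2\le\E|Z|^2 .
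\]
Therefore, by Claim~\ref{cl:two},
\[
D\ge\tfrac12d^2+\E\ip{X-X'}Z-\tfrac12\E|Z|^2=d^2-\tfrac12\E|Z-(X-X')|^2\ge d^2-\theta^2n/2 ,
\]
which is \eqref{eq:d}.

Next, Taylor's theorem and $X'-X=-Z+\theta Y$ give
\[
\E f(X')-\E f(X)\le-\E\ip{\nabla f(X)}Z+\theta\sqrt n\max_K|\nabla f|+\tfrac b2d^2 .
\]
By Claim~\ref{cl:sob} and the Sobolev chain rule, \eqref{eq:ibp} applies to $\xi=\nabla f\circ\nabla\psi$. Since $H\succeq0$,
\begin{align*}
-\E\ip{\nabla f(X)}Z&=-\theta\,\E\tr\big(\nabla^2f(X)H\big)\le\E\big[\|(\nabla^2f(X))_-\|_F\cdot\theta\|H\|_F\big]\\
&\le\Big(\E_\mu\|(\nabla^2f)_-\|_F^2\Big)^{1/2}\big(\E|Z|^2\big)^{1/2}.
\end{align*}
Finally, $(\E|Z|^2)^{1/2}\le d+\theta\sqrt n$. Substitute \eqref{eq:d} and let $\theta\to0$.
\end{proof}

\section{The Directed Poincar\'e Inequality}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\Lambda:=(\E_\mu\|(\nabla^2f)_-\|_F^2)^{1/2}$ is finite. Consider the convex cone
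\[
\mathcal H:=\Big\{e^V\sum_{i,j}\partial_i\partial_j\Sigma_{ij}\ :\ \Sigma\in C_c^\infty(\Omega;\R^{n\times n}),\ \Sigma(x)\succeq0\text{ for all }x\Big\}.
\]
Its elements are bounded, compactly supported and of mean zero under $\mu$. A function $g\in L^2(\mu)$ satisfies $\E_\mu[hg]\ge0$ for all $h\in\mathcal H$ exactly when its distributional Hessian is positive semidefinite. This holds exactly when $g$ agrees almost everywhere with a convex function. Thus $\mathcal C$ is the dual cone of $\mathcal H$, and in particular it is closed. By the bipolar theorem, the dual cone of $\mathcal C$ is the closure of $\mathcal H$ in $L^2(\mu)$.

It therefore suffices to prove (i) for $h\in\mathcal H$. Choose a convex body $K\subset\Omega$ whose interior contains the support of the corresponding $\Sigma$. Let $\mu_K$ be $\mu$ conditioned on $K$. For small $\eta>0$, the measure $\nu=(1-\eta h)\mu_K$ is a probability measure with
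\[
\nu\preceq_{\rm cx}\mu_K,\qquad D(\nu\|\mu_K)=\tfrac{\eta^2}2\E_{\mu_K}[h^2]+O(\eta^3).
\]
Apply Lemma~\ref{lem:main}, divide by $\eta$, and let $\eta\to0$. This gives
\[
-\E_{\mu_K}[hf]\le\Big(\tfrac12\E_{\mu_K}[h^2]\cdot\E_{\mu_K}\|(\nabla^2f)_-\|_F^2\Big)^{1/2}.
\]
Multiplying by $\mu(K)$ proves (i).

For (ii), let $g$ be the projection of $f$ onto the closed convex cone $\mathcal C$, and let $h=g-f$. Then $h$ lies in the dual cone of $\mathcal C$ and $\E_\mu[hg]=0$. By (i),
\[
\|h\|_2^2=-\E_\mu[hf]\le\|h\|_2\,\Lambda/\sqrt2 .
\]

Finally, let $\mu=\gamma$ and $f=x^\top Ax+(\text{affine})$. Put $h=x^\top A_-x-\tr A_-$. Then $f+h$ is convex and orthogonal to $h$. Gaussian integration by parts shows that $\E[hg]\ge0$ for all $g\in\mathcal C$. So $f+h$ is the projection of $f$, and both sides of (ii) equal $2\|A_-\|_F^2$.
\end{proof}

\section{Negative Influence and the Distance to Convex Sets}\label{sec:sets}

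In this section we prove Theorem~\ref{thm:sets}. We may assume $\tau\le\gamma(S)<1$, since otherwise $\emptyset$ or $\R^n$ is close enough to $S$. Write $\mathcal T=\{t_0,\dots,t_J\}$ with $t_j=2^j\tau$, so that $1\le t_J<2$. Set
\[
u_j=P_{t_j}\one_S,\qquad w_j=-\log u_j,\qquad \kappa_j^2=\frac1{e^{2t_j}-1}\le\frac1{2t_j},\qquad L=14\log(1/\tau).
\]
Let $m_j(x)$ and $\Sigma_j(x)$ be the mean and covariance of $G$ conditioned on $G\in S_{t_j,x}$. Differentiating the Gaussian kernel gives
\begin{equation}\label{eq:derivs}
\nabla w_j=-\kappa_jm_j,\qquad\nabla^2w_j=\kappa_j^2(I-\Sigma_j).
\end{equation}

\subsection{Comparing Consecutive Scales}

The first lemma says that if $u_j$ is extremely small at a typical point, then $u_{j+1}$ is small there too.

\begin{lemma}\label{lem:scales}
Let $E_j=\{w_j\ge16L,\ w_{j+1}<3L\}$ for $j<J$, and let $E_J=\{w_J\ge16L\}$. Then $\gamma(E_j)\le2e^{-L}$ for all $j\le J$.
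\end{lemma}
\begin{proof}
By \eqref{eq:derivs} and Fact~\ref{fact:levels}, $\sqrt{w_j}$ is $1/(2\sqrt{t_j})$-Lipschitz. So the sets $B=\{w_j\ge16L\}$ and $B'=\{w_j\le4L\}$ are at distance at least $4\sqrt{t_jL}$.

For $j<J$, we have $u_{j+1}=P_{t_j}u_j$ and $u_j\le e^{-4L}+\one_{B'}$. Fact~\ref{fact:sep} gives $\ip{\one_B}{u_{j+1}}\le2e^{-4L}$. Markov's inequality then gives $\gamma(E_j)\le2e^{-L}$.

For $j=J$, we have $\gamma(B')\ge\E u_J-e^{-4L}\ge\tau/2$. Since $t_J\ge1$, Fact~\ref{fact:sep} gives $\gamma(B)\le2e^{-4L}/\tau\le2e^{-L}$.
\end{proof}

\subsection{A Nearly Convex Function That Determines the Set}

Let $\delta=e^{-17L}$ and $a_j=64^j$. Define smooth bounded functions
\[
\phi_0=-\log(u_0+\delta),\qquad
\phi_j=a_j\big(-\log(u_j+\delta)-2L\big)\quad(1\le j\le J),\qquad
\phi=\log\sum_{j=0}^Je^{\phi_j}.
\]
Write $N=\max_{t\in\mathcal T}N_t(S)$. All implicit constants in the rest of this section are absolute.

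\begin{lemma}\label{lem:barrier}
$\E_\gamma\|(\nabla^2\phi)_-\|_F^2=O\big(\tau+\tau^{-488}N^{2/3}\big)$.
\end{lemma}
\begin{proof}
Let $p_j=e^{\phi_j-\phi}\le1$. The log-sum-exp function is convex, so $\nabla^2\phi\succeq\sum_jp_j\nabla^2\phi_j$. By \eqref{eq:derivs},
\[
\nabla^2\phi_j=a_j\kappa_j^2\Big[\frac{u_j}{u_j+\delta}(I-\Sigma_j)-\frac{\delta u_j}{(u_j+\delta)^2}\,m_jm_j^\top\Big].
\]
Put $r_j=u_j\|(I-\Sigma_j)_-\|_F$ and $\beta(u)=2\delta u\log(1/u)/(u+\delta)^2$. Then Fact~\ref{fact:levels} gives
\begin{equation}\label{eq:neg}
\|(\nabla^2\phi)_-\|_F\le\sum_ja_j\kappa_j^2\big(r_j/\delta+p_j\beta(u_j)\big).
\end{equation}

For the first term, Fact~\ref{fact:levels} gives $r_j^2\le9u_j$. Hence $r_j^3\le9u_jr_j=9\|\Inf[S_{t_j,x}]_-\|_F$, and so $\E r_j^2\le(9N)^{2/3}$.

For the second term, considering $u\ge\delta$ and $u<\delta$ separately shows that $\beta(u)\le36L$ for all $u\in(0,1]$. If $w_j<16L$, then $\delta/u_j\le e^{-L}$, so $\beta(u_j)\le32Le^{-L}$. If $w_j\ge16L$ at a point outside $E_j$, then $j<J$ and $u_{j+1}\le e^{-3L}$. At such a point,
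\[
\phi_{j+1}\ge64a_j(L-\log2)\ge32a_jL\qquad\text{and}\qquad\phi_j\le17a_jL,
\]
so $p_j\le e^{-L}$. In every case $p_j\beta(u_j)\le36L(e^{-L}+\one_{E_j})$. By Lemma~\ref{lem:scales}, this function has $L^2$ norm $O(Le^{-L/2})=O(L\tau^7)$.

Finally, $\sum_ja_j\kappa_j^2\le32^J/\tau\le32\tau^{-6}$ and $\delta^{-2}=\tau^{-476}$. Take $L^2$ norms in \eqref{eq:neg} and use $L^2\tau^2=O(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
Call a point $x$ \emph{good} if $|\one_S(x)-u_0(x)|\le1/4$ and, in case $x\in S$, also $u_j(x)\ge e^{-L}$ for all $j$.

The first condition fails with probability at most $4\NS_\tau(S)$. For the second, let $S_j=S\cap\{u_j<e^{-L}\}$. Then
\[
\gamma(S_j)^2\le\|P_{t_j/2}\one_{S_j}\|_2^2=\ip{\one_{S_j}}{P_{t_j}\one_{S_j}}\le e^{-L}\gamma(S_j),
\]
so $\gamma(S_j)\le e^{-L}$. The points that are not good therefore have measure $O(\NS_\tau(S)+\tau)$.

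At a good point of $S$, we have $e^\phi\le4/3+\sum_{j\ge1}e^{-a_jL}\le1.4$. At a good point outside $S$, we have $e^\phi\ge1/(1/4+\delta)\ge3$.

Let $g$ be the convex function given by Theorem~\ref{thm:main}(ii) for $\phi$, and consider the convex set $K=\{g\le\log2\}$. At every good point of $S\triangle K$ we have $|\phi-g|\ge1/3$. By Chebyshev's inequality and Lemma~\ref{lem:barrier},
\[
\gamma(S\triangle K)=O\big(\NS_\tau(S)+\tau+\tau^{-488}N^{2/3}\big).
\]
The weighted AM--GM inequality gives $\tau^{-488}N^{2/3}\le\tau+\tau^{-733}N$, which completes the proof.
\end{proof}

\section{The Query Complexity of Testing Convexity}\label{sec:test}

\subsection{The Tester}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Let $C\ge1$ be the constant of Theorem~\ref{thm:sets}, and put
\[
\tau=\Big(\frac{\eps}{100C\Gamma}\Big)^2,\qquad \eta=\frac{\eps\tau^C}{3C}.
\]
If $S$ is convex with surface area at most $\Gamma$, then $\NS_\tau(S)\le\eps/(50C)$ and every $N_t(S)$ is zero. If $\dist(S)\ge\eps$, then by Theorem~\ref{thm:sets} either $\NS_\tau(S)\ge\eps/(3C)$, or $N_t(S)\ge\eta$ for some $t\in\mathcal T$. So it suffices to estimate these quantities.

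The noise sensitivity is estimated to within $\eps/(10C)$ from $O(1/\eps^2)$ pairs of correlated Gaussian points.

To estimate $N_t(S)$, draw $k$ independent points $x\sim\gamma$. For each of them, average $m$ independent samples of the random matrix in \eqref{eq:inf} with $T=S_{t,x}$. Each sample costs two queries to $S$. Its squared Frobenius norm has mean at most $\E\|GG^\top-I\|_F^2\le2n^2$. Let $\widehat N_t$ be the average, over the $k$ points, of the Frobenius norm of the negative part of the resulting matrix.

Since $A\mapsto\|A_-\|_F$ is $1$-Lipschitz, and $\|\Inf[T]\|_F\le3$ by Fact~\ref{fact:levels},
\[
\E|\widehat N_t-N_t(S)|\le3/\sqrt k+n\sqrt{2/m}.
\]
Take $k$ to be a large constant times $|\mathcal T|^2/\eta^2$, and $m=n^2k$. By Markov's inequality and a union bound, with probability at least $5/6$ every $\widehat N_t$ is within $\eta/3$ of $N_t(S)$. All queries are chosen in advance, and there are $n^2\cdot\poly(\Gamma/\eps)$ of them.
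\end{proof}

\subsection{On the Tightness of Theorem~\ref{thm:test}}

We prove Theorem~\ref{thm:lower} using random quadrics with matching moments, an idea taken from \cite{CDST15,CDNSW24}. In place of the central limit theorem used there, we add Gaussian noise to the matrix and replace one rank-one term at a time. Related uses of Gaussian matrices and of rotation invariance appear in the sketching bounds of \cite{LW16,NSW22}.

Fix $c\in(0,1)$ and let $k=\lceil12/c\rceil$. Constants in this subsection may depend on $c$. Let $\lambda_{\rm yes}$ be the uniform distribution on $[0,1]$. Let $\pi$ be the polynomial of degree at most $k$ with $\int_0^1\pi(s)s^i\,ds=(-30)^i$ for $0\le i\le k$. For a small enough constant $p\in(0,1/100]$,
\[
\lambda_{\rm no}:=p\,\delta_{-30}+(1-p\pi(s))\one_{[0,1]}(s)\,ds
\]
is a probability measure with the same first $k$ moments as $\lambda_{\rm yes}$. Define
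\[
A=4I+\frac\Xi{\sqrt n}+\frac1n\sum_{j=1}^n\xi_j(g_jg_j^\top-I),\qquad S_A=\{x:x^\top Ax\le\tr A\}.
\]
Here $\Xi$ is a standard Gaussian vector in the space of symmetric matrices with the Frobenius inner product. The $g_j$ have law $\gamma$, and the $\xi_j$ all have law $\lambda_{\rm yes}$ or all have law $\lambda_{\rm no}$. All of these are independent. Call the two resulting matrices $A_{\rm yes}$ and $A_{\rm no}$.

\begin{lemma}\label{lem:far}
There is $\eps=\eps(c)>0$ such that, with probability $1-o(1)$, the set $S_{A_{\rm yes}}$ is an ellipsoid and $\dist(S_{A_{\rm no}})\ge\eps$.
\end{lemma}
\begin{proof}
Standard bounds for Gaussian matrices \cite{DS01} give $\|\Xi\|_{\rm op}\le2\sqrt n$ and $\sum_jg_jg_j^\top\preceq5nI$ with probability $1-o(1)$. In that event $A_{\rm yes}\succeq I$ and $\|A_{\rm no}\|_{\rm op}\le200$.

In the second case, let $U=\{j:\xi_j=-30\}$. With probability $1-o(1)$ we have $pn/2\le|U|\le2pn$, and the $|U|$ nonzero eigenvalues of $\frac1n\sum_{j\in U}g_jg_j^\top$ are at least $1/2$. For a unit vector $v$ in the span of these $g_j$,
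\[
v^\top A_{\rm no}v\le4+2+5+60p-15<-1 .
\]

Fix such a matrix $A$. Let $F$ be the span of its eigenvectors with eigenvalue at most $-1$, so that $\dim F\ge pn/2$. Let $x\sim\gamma$, and let $z$ be an independent centered Gaussian vector on $F$ with variance $n^{-1/2}$ in each direction. With $Q(x)=x^\top Ax-\tr A$,
\[
Q(x\pm z)=Q(x)\pm2x^\top Az+z^\top Az .
\]
With probability $1-o(1)$, we have $z^\top Az\le-p\sqrt n/4$ and $|x^\top Az|\le n^{1/3}$. Since $\|A\|_F=\Theta(\sqrt n)$ and $\|A\|_{\rm op}=O(1)$, the Berry--Esseen theorem gives $0<Q(x)\le p\sqrt n/8$ with probability $\Omega(1)$. So with probability $\Omega(1)$, we have $x\notin S_A$ while both points $x\pm z$ lie in $S_A$.

In that event, any convex set $K$ disagrees with $S_A$ at one of these three points. The density of $x\pm z$ with respect to $\gamma$ has second moment $(1-1/n)^{-\dim F/2}\le2$. Writing $d=\gamma(S_A\triangle K)$, Cauchy--Schwarz gives $d+2\sqrt{2d}\ge\Omega(1)$.
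\end{proof}

\begin{lemma}\label{lem:tv}
Let $\Pi$ be the orthogonal projection onto a subspace of symmetric matrices of dimension $q\le n^{2-c}$. Then the total variation distance between $\Pi A_{\rm yes}$ and $\Pi A_{\rm no}$ is $o(1)$, uniformly in $\Pi$.
\end{lemma}
\begin{proof}
We have $\sqrt n\,\Pi(A-4I)=\Pi\Xi+\sum_j\xi_jZ_j$, where $Z_j=\Pi(g_jg_j^\top-I)/\sqrt n$. Change the law of the $\xi_j$ one at a time. The other summands are independent additive noise, so it suffices to prove
\[
d_{\rm TV}(\Pi\Xi+\xi Z,\ \Pi\Xi+\xi'Z)=o(1/n),
\]
where $\xi\sim\lambda_{\rm yes}$, $\xi'\sim\lambda_{\rm no}$ and $Z=Z_1$.

The variable $\|Z\|_F^2$ is a non-negative degree-$4$ polynomial in $g_1$, with mean $2q/n\le2n^{1-c}$. By hypercontractivity, the event $\mathcal G=\{\|Z\|_F^2\le n^{1-c/2}\}$ fails with probability $o(1/n)$.

On $\mathcal G$, the difference of the two laws has the following density with respect to the standard Gaussian law of $\Pi\Xi$:
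\[
\Delta(y)=\int\E\Big[\one_{\mathcal G}\,e^{s\ip Zy-s^2\|Z\|_F^2/2}\Big]\,d(\lambda_{\rm yes}-\lambda_{\rm no})(s).
\]
Let $b_\ell=\int s^\ell\,d(\lambda_{\rm yes}-\lambda_{\rm no})$. Then $b_\ell=0$ for $\ell\le k$, and $|b_\ell|\le2\cdot30^\ell$ for all $\ell$. Let $(Z',\mathcal G')$ be an independent copy of $(Z,\mathcal G)$, built from a vector $g'$. Squaring $\Delta$ and integrating over $y$ gives
\[
\|\Delta\|_2^2=\sum_{\ell>k}\frac{b_\ell^2}{\ell!}\,\E\big[\one_{\mathcal G}\one_{\mathcal G'}\ip Z{Z'}^\ell\big].
\]
Given $Z$, we have $\ip Z{Z'}=\ip Z{g'g'^\top-I}/\sqrt n$. On $\mathcal G$, its conditional $L^\ell$ norm is at most $\sqrt2\,\ell\,n^{-c/4}$. Since $\ell^\ell/\ell!\le e^\ell$,
\[
\|\Delta\|_2^2\le4\sum_{\ell>k}\big(900\sqrt2\,e\,n^{-c/4}\big)^\ell=O(n^{-3}).
\]
Hence $\|\Delta\|_1=O(n^{-3/2})$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
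By Lemma~\ref{lem:far} and averaging over the algorithm's randomness, it suffices to show that a deterministic algorithm distinguishes $S_{A_{\rm yes}}$ from $S_{A_{\rm no}}$ with advantage $o(1)$.

The answer to a query $x$ is determined by $\ip{xx^\top-I}A$. So Lemma~\ref{lem:tv} gives the non-adaptive bound.

Now consider an adaptive algorithm with $q\le n^{1-c}$ queries. Run Gram--Schmidt on the queries, padding when necessary, to obtain orthonormal vectors $v_1,\dots,v_q$ such that the first $r$ queries lie in the span of $v_1,\dots,v_r$. The first $r$ answers are determined by
\[
\mathcal D_r:=\big(\tr A,\ (v_i^\top Av_j)_{i,j\le r}\big).
\]

We claim that there is an orthogonal matrix $O_r$, determined by $\mathcal D_{r-1}$ and with first columns $v_1,\dots,v_r$, such that $O_r^\top AO_r$ has the same law as $A$. We induct from $O_0=I$. Write $O_{r+1}=O_rR$, where $R$ is orthogonal, fixes the first $r$ standard basis vectors, and is a function of $\mathcal D_r$. The data $\mathcal D_r$ consist of the trace and the upper left $r\times r$ block of $O_r^\top AO_r$. The law of $A$ is invariant under orthogonal conjugation, and conjugation by a matrix that fixes the first $r$ basis vectors preserves these data. So the conditional law of $O_r^\top AO_r$ given $\mathcal D_r$ is invariant under conjugation by $R$. This proves the claim.

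Under either distribution, the algorithm's output is thus the same function of data distributed as the trace and the upper left $q\times q$ block of $A$. These are at most $q^2+1\le n^{2-c}$ fixed linear measurements, and Lemma~\ref{lem:tv} applies again.
\end{proof}

\end{document}
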